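# Universality of three-dimensional sandpile avalanches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the avalanche exponents of the Abelian sandpile on $\mathbb Z^3$. Up to polylogarithmic factors, a grain added to the stationary sandpile topples a given site at distance $n$ with probability $n^{-1}$, causes an avalanche of diameter at least $n$ with probability $n^{-1}$, and causes at least $n$ topplings with probability $n^{-1/3}$. The same holds on every transitive graph of cubic growth, and on a large class of non-transitive graphs. The proof rests on a new concavity inequality, which compares the sandpile with a sandpile in a sparse random directed environment.

## 1 Introduction

The **Abelian sandpile** [BTW, D] is the original model of self-organized criticality. Its central prediction is that the avalanches caused by adding one grain at stationarity obey power laws, with exponents depending only on the dimension. Hutchcroft [H] proved this in dimensions $d\ge5$, where the exponents take mean-field values. In this paper we treat dimension three, where they do not. We show that the tail exponent of the diameter is $1$ and that of the size is $1/3$. The latter is the value $\tau=4/3$ predicted in the physics literature; see [KLGP] and the references there.

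An avalanche is a sequence of *waves*, which are counted by two-component spanning forests [IKP]. Counting all large waves gives an upper bound on the probability of a large avalanche. Counting only the last wave of each avalanche gives a lower bound. These bounds agree when $d\ge5$, but have different exponents when $d=3$. We show that the upper bound is the correct one. Thus we must rule out that large waves come in long bursts, although the joint law of successive waves has no known tractable description.

**About the proofs.** There are three steps.

1. The probability that a site topples, multiplied by the number of spanning trees, is a *concave function of each row of the toppling matrix* other than that of the source. For a lower bound we may therefore randomize these rows in any mean-preserving way.
2. We give the edges at distance $r$ from the source Gamma weights with shape slightly larger than $1/r$. Most vertices then have only one outgoing edge of appreciable weight. A time-reversal identity shows that the Green's function nevertheless keeps its usual order of magnitude.
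3. In this environment the number of topplings is an exactly harmonic function outside a sparse set of *junctions*. The random walk in the environment meets only polylogarithmically many of them, so the number of topplings is close to its mean.

### 1.1 Relation to other work

- Járai and Redig [JR] proved that avalanches on $\mathbb Z^3$ are finite. Bhupatiraju, Hanson, and Járai [BHJ] obtained polynomial bounds. Their lower bounds have exponents $3-\beta\approx1.376$ for the diameter and $(3-\beta)/3\approx0.459$ for the size, where $\beta$ is the growth exponent of loop-erased random walk.
- Li, Liu, and Shiraishi [LLS] computed the exponents of a single wave on $\mathbb Z^3$, which gives our *upper* bounds up to factors $n^{o(1)}$. One version of their preprint also announces the lower bounds, by identifying the law of the first wave with that of the two-component forest. This identification is not valid, because the forests count all waves. It would imply that no later wave contains a neighbour of the origin, which fails when all heights in a $5\times5\times5$ cube around the origin are maximal. Another version of the preprint claims only improved bounds.
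- Hutchcroft and Sousi [HS] studied logarithmic corrections in dimension four, and Bou-Rabee [B] proved that planar avalanches are finite. Our method gives nothing in the plane.
- We borrow several tools. The real-valued sandpile of Section 2.2 is a form of Gabrielov's model [G]. The time reversal of Dirichlet environments is due to Sabot [S]; see also [ST]. Lemma 2.2 uses the dynamical method of [H]. Replacing a threshold by a random outgoing edge is reminiscent of the live-edge representation in [KKT], and counts of edges leaving a tree branch also appear in [B].

### 1.2 Basic definitions

Throughout, $G$ is an infinite, connected, simple graph of bounded degree. It has Laplacian $\Delta f(x)=\sum_{y\sim x}(f(x)-f(y))$ and Green's function $\mathbf G=\Delta^{-1}$. We assume that
$$|B(x,r)|\asymp r^3\quad(r\geq1)\qquad\text{and}\qquad \mathbf G(x,y)\asymp(1+d(x,y))^{-1}.\tag{1.1}$$
This holds if $G$ is $3$-Ahlfors regular and satisfies Gaussian heat kernel estimates. In particular it holds for every transitive graph of cubic growth [HSC].

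A **sandpile** on a finite set $\Lambda$ is a function $\sigma:\Lambda\to\{0,1,\dots\}$. A vertex $x$ with $\sigma(x)\ge\deg x$ **topples** by sending a grain to each neighbour, and grains leaving $\Lambda$ are lost. Adding a grain and toppling until no vertex can topple permutes the **recurrent** sandpiles. We refer to [J] for this and the other standard facts used below.

A **uniform recurrent sandpile** on $G$ is any weak limit of uniformly chosen recurrent sandpiles along an exhaustion by finite connected sets. On $\mathbb Z^3$ this is the measure constructed in [AJ]. When a grain is added at $v$, we write $\mathrm{AvC}_v$ for the set of vertices that topple and $|\mathrm{Av}_v|$ for the total number of topplings.

### 1.3 Avalanche exponents

**Theorem 1.1.** *Let $G$ satisfy (1.1), for example $G=\mathbb Z^3$. There is a constant $C$ such that, in a uniform recurrent sandpile on $G$,*
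$$n^{-1}\log^{-C}n\;\preceq\;\mathbb P(\operatorname{diam}\mathrm{AvC}_v\ge n)\;\preceq\; n^{-1}\log^2n$$
*and*
$$n^{-1/3}\log^{-C}n\;\preceq\;\mathbb P(|\mathrm{AvC}_v|\ge n)\;\le\;\mathbb P(|\mathrm{Av}_v|\ge n)\;\preceq\; n^{-1/3}\log^{4/3}n$$
*for every vertex $v$ and every $n\ge2$.*

We deduce this from a pointwise estimate.

**Theorem 1.2.** *In the same setting there is a constant $C$ such that*
$$R^{-1}\log^{-C}R\;\le\;\mathbb P(z\in\mathrm{AvC}_v)\;\preceq\; R^{-1}$$
*whenever $R=d(v,z)\ge C$.*

We have not optimized the logarithmic factors, and we do not obtain bounds up to constants.

**Notation.** Constants, including those implicit in $\asymp,\preceq,\succeq$, depend only on $G$. Diameters are measured in the graph metric of $G$. An oriented edge $e$ has tail $e^-$ and head $e^+$.

## 2 Background

### 2.1 Environments and forests

Fix a finite connected set $\Lambda$ and identify its complement to a vertex $\partial$. An **environment** assigns a weight $\omega(e)\ge0$ to each oriented edge with tail in $\Lambda$. The weights of the edges leaving $x$ form the **row** of $x$, and their sum is $\omega(x)$. Edges of positive weight are **open**. For functions vanishing at $\partial$, put
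$$L_\omega f(x)=\sum_{e^-=x}\omega(e)\bigl(f(x)-f(e^+)\bigr),\qquad \tau(\omega)=\det L_\omega,$$
and let $\mathbf G_\omega=L_\omega^{-1}$ when $\tau(\omega)>0$. When $\omega\equiv1$ we write $\Delta$, $\tau_\Lambda$ and $\mathbf G_\Lambda$.

Let $\mathcal F$ be the set of spanning trees oriented towards $\partial$. Let $\mathcal F_y$ be the set of spanning forests oriented towards the two roots $y$ and $\partial$, and let $T_y$ denote the component of $y$. With $\omega^F=\prod_{e\in F}\omega(e)$, the matrix-tree theorem gives
$$\tau(\omega)=\sum_{F\in\mathcal F}\omega^F,\qquad \tau(\omega)\mathbf G_\omega(x,y)=\sum_{F\in\mathcal F_y}\omega^F\,\mathbb 1(x\in T_y).\tag{2.1}$$
In particular $|\mathcal F_y|=\tau_\Lambda\mathbf G_\Lambda(y,y)\preceq\tau_\Lambda$.

The **branch** $\gamma(x)$ is the path in the forest from $x$ to its root. A **segment** is a subpath of a branch, and the **past** of $v$ is $\{x:v\in\gamma(x)\}$. By Wilson's algorithm [LP], the branches of a uniform element of $\mathcal F$ or $\mathcal F_y$ can be sampled in any order by loop-erased random walks.

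### 2.2 Sandpiles in an environment

Suppose that $\tau(\omega)>0$. For $\eta\in\mathbb R^\Lambda$, the set of $k\in\mathbb Z^\Lambda$ with $L_\omega k\ge\eta$ is nonempty, bounded below, and closed under minima. Let $U(\eta)$ be its least element. Then $U$ is increasing, and
$$U(\eta+L_\omega k)=U(\eta)+k\quad(k\in\mathbb Z^\Lambda),\qquad 0\le L_\omega U(\eta)(x)-\eta(x)<\omega(x).\tag{2.2}$$
The last inequality holds because otherwise the value at $x$ could be lowered by one.

The same construction works on any subset of $\Lambda$ with integer boundary values. The least solution is increasing in the boundary values, and commutes with adding an integer constant to all of them. The restriction of $U(\eta)$ to a subset is the least solution there with its own boundary values.

Fix a source $o\in\Lambda$ and an integer $n\geq1$. Under $\mathbf P_\omega$, let $\eta$ be uniform on the torus $\mathbb R^\Lambda/L_\omega\mathbb Z^\Lambda$, which has volume $\tau(\omega)$. The **odometer** is
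$$u=U(\eta+n\delta_o)-U(\eta)\ge0 .$$

When $\omega\equiv1$, this counts the topplings caused by adding $n$ grains at $o$ to a uniform recurrent sandpile on $\Lambda$. To see this, note that the unit cubes $\{\eta:\lceil\eta\rceil=\sigma-\deg+1\}$ with $\sigma$ recurrent form a fundamental domain. On such a cube, $\Delta k\ge\eta$ means $\sigma-\Delta k\le\deg-1$. By Dhar's burning test, stabilizing $\sigma+m\Delta\mathbb 1$ topples each vertex $m$ times. The least action principle [FLP], applied to $k+m$ for large $m$, shows that any such $k$ is nonnegative. Hence $U(\eta)=0$, and the same principle identifies $U(\eta+n\delta_o)$ with the number of topplings.

### 2.3 Random walk estimates

For a path $\pi$ and a set $D$, let $N_t(\pi,D)$ be the largest number of subpaths of $\pi$, on non-overlapping time intervals, that each start in $D$ and have diameter at least $t$.

**Lemma 2.1.** *Let $X$ be simple random walk on $G$ and let $1\le t\le r$.*

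1. *A path of diameter at least $t$ has capacity $\succeq t/\log 2t$. If $X$ starts within distance $2t$ of it, then $X$ hits it before moving distance $Ct$ with probability $\succeq1/\log 2t$.*
2. *For every starting point, $N=N_t(X,B(x,r))$ satisfies $\mathbb EN\preceq(r/t)^2$ and $\mathbb P(N>m(r/t)^2)\preceq e^{-cm}$.*

*Proof.* By (1.1), for large $C$ the Green's function killed outside $B(w,Ct)$ is $\succeq1/t$ on $B(w,3t)$.

For item 1, let $v_0$ be the vertex of the path nearest to $X_0$. Choose $v_i$ on the path with $d(v_0,v_i)=i$ for $i\le t/2$. Then $\sum_j\mathbf G(v_i,v_j)\preceq\log 2t$ for each $i$, which gives the capacity bound. The killed walk visits these vertices $\succeq1$ times in expectation, which gives the hitting bound.

For item 2, divide the walk into successive stages. Each begins at the next visit to $B(x,r)$ and ends when the walk has moved distance $t/4$. Every subpath counted by $N$ contains the end of a different stage. A stage has expected duration $\succeq t^2$, while the expected total time in $B(x,2r)$ is $\preceq r^2$. This bounds the mean number of stages, and the strong Markov property gives the tail. ∎

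**Lemma 2.2.** *For $v\in\Lambda$ and $r\ge1$, the number of $F\in\mathcal F_v$ in which $T_v$ reaches distance $r$ from $v$ is $\preceq\tau_\Lambda r^{-1}\log^2(2r)$.*

*Proof.* In a uniform element of $\mathcal F_v$, the tree $T_v$ is stochastically dominated by the tree of $v$ in the $v$-wired uniform spanning forest of $G$ [LP, Section 10.1]. By [H, Section 3], there is a stationary process $(\mathfrak F_s)$ of such forests, driven by a Poisson process of trajectories, with the following properties.

- The forest $\mathfrak F_0$ is independent of the trajectories arriving in $[-\varepsilon,0)$.
- Trajectories hit a finite set $K$ at a rate between $\operatorname{Cap}K$ and $\operatorname{Cap}K+3\deg v$.
- If $v$ is not hit in $[-\varepsilon,0)$, then its tree in $\mathfrak F_{-\varepsilon}$ consists of the vertices of its tree in $\mathfrak F_0$ whose paths to $v$ are not hit.

The tree of $v$ has $\preceq r^2$ vertices in $B(v,r)$ in expectation. By Lemma 2.1, it therefore reaches distance $r$ with probability $\preceq\varepsilon+r^2e^{-c\varepsilon r/\log 2r}$. Take $\varepsilon=Cr^{-1}\log^2(2r)$. ∎

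## 3 A comparison inequality

Fix $o,z\in\Lambda$ and $n\ge1$. Put $J(\omega)=\tau(\omega)\mathbf P_\omega(u(z)>0)$, with $J(\omega)=0$ if $\tau(\omega)=0$.

**Theorem 3.1.** *For each $y\ne o$, the function $J$ is concave in the row of $y$ when the other rows are fixed.*

We first record the consequence that we need. For a random environment with law $\mathbb P$, let $\mathbb P^\tau$ be the law with density $\tau(\omega)/\mathbb E\tau(\omega)$.

**Corollary 3.2.** *Suppose that the rows of $\omega$ are independent, that the row of $o$ is identically $1$, and that $\mathbb E\omega(e)\in(0,\infty)$ depends only on $e^-$. Then the uniform recurrent sandpile on $\Lambda$ satisfies*
$$\mathbb P_\Lambda(z\in\mathrm{AvC}_o)\ge\frac1n\,\mathbb E^\tau\bigl[\mathbf P_\omega(u(z)>0)\bigr].$$

*Proof.* Jensen's inequality, applied one row at a time, gives $J(\mathbb E\omega)\ge\mathbb EJ(\omega)$. Also $\tau(\mathbb E\omega)=\mathbb E\tau(\omega)$. Multiplying a row other than that of $o$ by a constant does not change the law of $u$. Hence $J(\mathbb E\omega)/\tau(\mathbb E\omega)$ is the probability that $n$ grains added at $o$ topple $z$ in the usual sandpile. Adding the grains one at a time and using stationarity bounds this by $n\mathbb P_\Lambda(z\in\mathrm{AvC}_o)$. ∎

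*Proof of Theorem 3.1.* We may assume that every vertex has an open path to $\{y,\partial\}$, since otherwise $J=0$ for every row $a$ at $y$. Write $\eta=(\zeta,t)$ with $t=\eta(y)$.

Let $W(\zeta,k)$ be the least integer function that equals $k$ at $y$ and satisfies $L_\omega W\ge\zeta$ off $y$. It does not depend on $a$. It is increasing in $\zeta$, and $0\le W(\zeta,k+1)-W(\zeta,k)\le1$. Thus
$$f_a(\zeta,k)=\sum_{e^-=y}a(e)\bigl(k-W(\zeta,k)(e^+)\bigr)$$
is linear in $a$, nondecreasing in $k$, and nonincreasing in $\zeta$.

If $\tau>0$, then $U(\eta)=W(\zeta,k)$ for the least $k$ with $f_a(\zeta,k)\ge t$. If $\tau=0$, then $y$ has no open path to $\partial$, so $f_a(\zeta,k)$ is constant in $k$.

First suppose that $z=y$ or that $z$ has an open path to $y$. Up to an error bounded in $k$, the value $W(\zeta,k)(z)$ is $k$ times the positive probability that the walk in $\omega$ from $z$ hits $y$. So
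$$m(\zeta,j)=\max\{k:W(\zeta,k)(z)\le j\}$$
is finite. When $\tau>0$, we have $U(\eta)(z)\le j$ if and only if $t\le f_a(\zeta,m(\zeta,j))$.

Let $\mathcal Z=\{\zeta:W(\zeta,0)\equiv0,\ m(\zeta,0)=0\}$, which does not depend on $a$. The set $\{\eta:\zeta\in\mathcal Z,\ U(\eta)(z)=0\}$ is a fundamental domain. Indeed, $\eta-L_\omega k$ belongs to it precisely when $k=W\bigl(\zeta,m(\zeta,U(\eta)(z))\bigr)$.

The fibre of this domain over $\zeta$ is the interval $f_a(\zeta,m(\zeta,-1))<t\le0$. Put $\zeta'=\zeta+n\delta_o$. On the fibre, $u(z)>0$ if and only if $t>f_a(\zeta',m(\zeta',0))$. This threshold is nonpositive because $m(\zeta',0)\le0$. Therefore
$$J=\int_{\mathcal Z}\min\bigl\{-f_a(\zeta,m(\zeta,-1)),\,-f_a(\zeta',m(\zeta',0))\bigr\}\,d\zeta .$$
The formula also holds when $\tau=0$, since the first entry then vanishes. The integrand is a minimum of two linear functions of $a$, so $J$ is concave.

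If $z$ has no open path to $y$, then $u(z)$ depends on $\zeta$ but not on $t$ or $a$. The fundamental domain $\{U=0\}$ gives
$$J=-\int_{\{W(\zeta,0)\equiv0\}}\mathbb 1(u(z)>0)\,f_a(\zeta,-1)\,d\zeta,$$
which is linear in $a$. ∎

## 4 The Gamma environment

Fix vertices $o,z$ with $R=d(o,z)$ large, and put
$$\lambda=\log R,\qquad B_1=B(o,R^2),\qquad B_2=B(o,2R^2),\qquad \alpha(x)=\frac{\lambda^{13}}{1+d(x,\{o,z\})}.$$
Let $\Lambda\supset B(o,R^3)$ be large enough that $\mathbf G_\Lambda\ge\mathbf G/2$ on this ball. All estimates below are uniform in $\Lambda$.

Define the environment as follows. Edges leaving $o$ have weight $1$. Every other edge $e$ receives an independent Gamma weight of shape $\alpha(e^-)$ and scale $1$. Finally, weights smaller than $R^{-7}$ on edges with tail in $B_2$ are replaced by zero. The resulting law $\mathbb P$ satisfies the hypotheses of Corollary 3.2.

**Proposition 4.1.** $\ \mathbb P^\tau\bigl(\mathbf G_\omega(z,o)\ge\frac12\mathbf G_\Lambda(z,o)\bigr)\succeq1$.

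The ratio of these two Green's functions is a likelihood ratio between noisy observations of two random forests. We shall show that the observations are hard to tell apart.

### 4.1 Time reversal

In this subsection we work on an arbitrary finite connected multigraph. Let $a\neq b$ be vertices, let $c$ be the effective conductance between them, and let $\alpha$ be any positive function.

For an oriented forest $F$, let $\Gamma_F$ be the law of independent Gamma weights of shapes $\alpha(e^-)+\mathbb 1(e\in F)$, on the edges with $e^-\notin\{a,b\}$. This is $\Gamma_\emptyset$ biased by the product of the weights on $F$. For a law $\mu$ on forests, let $\Gamma\mu=\int\Gamma_F\,d\mu(F)$.

Call $h$ **admissible** if $h(a)=1$, $h(b)=0$, and both $h>0$ and $\nu:=\Delta h\ge0$ off $b$. Let $\mathsf T$ be the uniform spanning tree law, oriented towards $b$. Let $\mathsf F_h$ be the law on forests with roots $a,b$ whose probabilities are proportional to $\nu(T_a)$. By (2.1) and $h(a)=1$,
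$$\sum_F\nu(T_a)=\text{the number of spanning trees}.\tag{4.1}$$

**Lemma 4.2.** *If $h$ is admissible, $\kappa\ge3$, and $\alpha\ge2\kappa^2h/c$ off $\{a,b\}$, then $\|\Gamma\mathsf F_h-\Gamma\mathsf T\|_{\mathrm{TV}}\le C\kappa^{-1/2}$ for a universal constant $C$.*

*Proof.* We use Sabot's lemma [S, Lemma 1] in the following form. Give the edges of a finite strongly connected digraph independent Gamma weights $\omega$ of scale $1$. Suppose that at each vertex the incoming and outgoing shapes have the same sum. Let $\pi$ be the stationary measure of the chain with jump rates $\omega$. Then the weights $\check\omega(-e)=\pi(e^-)\omega(e)/\pi(e^+)$ on the reversed edges are again independent Gamma variables with the original shapes.

The lemma is usually stated for transition probabilities. The form above follows because the row sums are independent of these probabilities and are unchanged by reversal. Parallel edges can be handled by subdivision.

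Let $\mathbf G_b$ be the Green's function killed at $b$, and put $g=c\,\mathbf G_b(\cdot,a)$. The maximum principle gives $g\le h$. Adding independent Gamma noise can only decrease total variation. So we may assume that
$$\alpha=(\kappa g+\kappa^2h)/c,\qquad\text{and hence}\qquad\Delta\alpha=\kappa\delta_a+\kappa^2\nu/c .$$
Give the edges leaving $a$ shape $\alpha(a)$ as well. Let the edges leaving $b$ be an edge $e_*$ to $a$ of shape $\kappa$, together with an edge of shape $\kappa^2\nu(x)/c$ to each $x$ with $\nu(x)>0$. The shapes now balance at every vertex. In particular, the digraph is strongly connected.

Bias the weights by $\tau(\omega)$, the total weight of trees rooted at $b$. This leaves the edges out of $b$ unchanged and independent of the rest. The generator of $\check\omega$ is conjugate to the transpose of that of $\omega$ by a diagonal matrix, so $\tau(\check\omega)=\tau(\omega)$. Under the biased law, $\check\omega(-e_*)$ is therefore a mixture of Gamma variables of shapes $\kappa$ and $\kappa+1$. By Cauchy–Schwarz,
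$$\mathbb E\Bigl|\frac{\omega(e_*)}{\check\omega(-e_*)}-1\Bigr|\le C\kappa^{-1/2}.$$
On the other hand, stationarity gives
$$\frac{\omega(e_*)}{\check\omega(-e_*)}=\frac{\pi(a)}{\pi(b)}=\sum_{e^-=b}\omega(e)\,\mathbf G_\omega(e^+,a),$$
where $\mathbf G_\omega$ is killed at $b$. Averaging over the row of $b$ yields $\mathbb E|X+Y-1|\le C\kappa^{-1/2}$, where
$$X=\kappa\,\mathbf G_\omega(a,a),\qquad Y=\frac{\kappa^2}{c}\sum_x\nu(x)\mathbf G_\omega(x,a).$$
By (2.1), $\mathbb E\,\mathbf G_\omega(x,a)=\mathbf G_b(x,a)/\alpha(a)$ under the biased law. Thus $\mathbb EX=1/(1+\kappa)$ and $\mathbb EY=\kappa/(1+\kappa)$, and so $\mathbb E|Y/\mathbb EY-1|\le C\kappa^{-1/2}$.

The rows other than those of $a$ and $b$ have law $\Gamma\mathsf T$. By (2.1), a further bias by $Y$ gives them law $\Gamma\mathsf F_h$. The claim follows. ∎

### 4.2 Passing between scales

We return to $\Lambda$, with $a=o$, $b=\partial$, and our chosen $\alpha$.

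**Lemma 4.3.** *Let $1\le r\le R$. Let $h,h'$ be admissible, equal to $1$ on $B(o,r)$, and $\preceq r/(1+d(\cdot,\{o,z\}))$. Then $\|\Gamma\mathsf F_h-\Gamma\mathsf F_{h'}\|_{\mathrm{TV}}\preceq\lambda^{-2}$.*

*Proof.* Reveal the tree $A$ that is the component of $o$ in the restriction of the forest to $B(o,r)$. Form $G_A$ by deleting the edges between $A$ and $B(o,r)\setminus A$, and contracting $A$ to a vertex $a$. Forests consistent with $A$ correspond to forests of $G_A$ with roots $a,\partial$. Since $h$ is constant on the ball, it has the same Laplacian on $G_A$, with the mass on $A$ collected at $a$.

By (4.1), the probability of $A$ under either $\mathsf F_h$ or $\mathsf F_{h'}$ is
$$\frac{\#\{\text{spanning trees of }G_A\}}{\tau_\Lambda}=c_A\,\frac{\#\{F\in\mathcal F_o\text{ consistent with }A\}}{\tau_\Lambda},$$
where $c_A$ is the effective conductance between $a$ and $\partial$ in $G_A$. If $c_A>0$, then $A$ reaches distance $r$. Lemma 2.2 therefore shows that $c_A\le r\lambda^{-4}$ with probability $\preceq\lambda^{-2}$.

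Otherwise, Lemma 4.2 applies on $G_A$ with $\kappa=\lambda^4$, to both $h$ and $h'$. The two conditional laws of the weights on $G_A$ are then within $O(\lambda^{-2})$ of a common law. The remaining weights are conditionally independent of these, with a law determined by $A$. ∎

*Proof of Proposition 4.1.* Let $h_j(x)$ be the probability that simple random walk from $x$ hits $B(o,2^j)$ before $\partial$. This function is admissible, and $h_j(x)\preceq2^j/(1+d(o,x))$ by (1.1).

Choose $m$ with $R\preceq2^m\le R/4$ such that $h_m\le\frac12$ on the sphere of radius $\lfloor R/2\rfloor$ about $o$. Let $g$ be the Green's function with pole $z$, killed on $B(o,2^m)\cup\{\partial\}$. Since $g\preceq1/R$ on that sphere, there is $s\asymp R$ with $sg\le1-h_m$ there. The maximum principle extends this inequality to the inside of the sphere. It follows that $h_*=h_m+sg$ is admissible and equals $1$ on $B(o,2^m)$. Moreover $\Delta h_*(z)=s$.

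Lemma 4.2 gives $\|\Gamma\mathsf T-\Gamma\mathsf F_{h_0}\|_{\mathrm{TV}}\preceq\lambda^{-2}$. Applying Lemma 4.3 to consecutive terms of $h_0,\dots,h_m,h_*$ gives
$$\|\Gamma\mathsf T-\Gamma\mathsf F_{h_*}\|_{\mathrm{TV}}\preceq\lambda^{-1}.$$
Let $\mathsf F_z$ be uniform on the forests in $\mathcal F_o$ with $z\in T_o$. Then $\mathsf F_{h_*}\ge s\mathbf G_\Lambda(z,o)\mathsf F_z\ge c_0\mathsf F_z$ for a constant $c_0>0$.

It remains to account for the truncation. Let $\mathbb P_F$ be $\mathbb P$ biased by $\omega^F$. This is the truncation of $\Gamma_F$, conditioned on no edge of $F$ being set to zero. The event conditioned on has probability at least $1-R^{-7}|B_2|=1-O(1/R)$.

Now $\mathbb P^\tau=\int\mathbb P_F\,d\mathsf T$. With $\mathbb Q=\int\mathbb P_F\,d\mathsf F_z$, we conclude that
$$\mathbb P^\tau(E)\ge c_0\mathbb Q(E)-O(1/\lambda)$$
for every event $E$. By (2.1), on $\{\tau>0\}$ the density of $\mathbb Q$ with respect to $\mathbb P^\tau$ is $\mathbf G_\omega(z,o)/\mathbf G_\Lambda(z,o)$. The event that $\tau>0$ and this density is below $\frac12$ has $\mathbb Q$-probability at most $\frac12$. Take $E$ to be its complement. ∎

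## 5 Junctions

Call $y$ a **junction** if $y=o$, or if there are open paths from $y$ to $o$ and from $y$ to $\partial$ that share only $y$. The goal of this section is the following estimate.

**Proposition 5.1.** *The random variable*
$$S=\sum_{y\in B_1}\mathbf G_\omega(z,y)\,\omega(y)\,\mathbb 1(y\text{ is a junction})$$
*satisfies $\mathbb E^\tau S\le\lambda^C$.*

Its relevance comes from the next lemma.

**Lemma 5.2.** *If $\tau(\omega)>0$ and $y$ is not a junction, then $L_\omega u(y)=0$.*

*Proof.* By Menger's theorem, some vertex $v\ne y$, possibly $o$ or $\partial$, lies on every open path from $y$ to $\{o,\partial\}$. Let $P$ be the set reachable from $y$ by open paths avoiding $v$. It contains neither $o$ nor $\partial$, and every open edge leaving it ends at $v$.

On $P$, both $U(\eta)$ and $U(\eta+n\delta_o)$ are least solutions of the same inequalities. The only relevant boundary value is at $v$. Hence $u$ is constant on $P\cup\{v\}$. ∎

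We use the following notation. Let $\operatorname{size}A=1+\operatorname{diam}A$, with $\operatorname{size}A=\infty$ if $\partial\in A$. Put
$$\rho(x)=d\bigl(x,\{o,z\}\cup B_2^c\bigr),\qquad\xi(x)=\lambda^{-26}\rho(x),\qquad w_x(t)=\min\{1,t/\xi(x)\}.$$
A Gamma variable of shape $\alpha\le1$ exceeds $\delta<1$ with probability at most $2\alpha(1+\log\delta^{-1})$. So under $\mathbb P_F$ the edges of $F$ are open, and each other edge $f$ is open independently with probability
$$p(f)\le\lambda^{15}/\rho(f^-).\tag{5.1}$$

### 5.1 Edges leaving a branch

Call a forest **good** if the following hold for all $a,x\in B_2$ and all integers $1\le t\le r\le R^2$.

1. $N_t(\gamma(a),B(x,r))\le\lambda^2(r/t)^2$.
2. If $\pi$ is a segment starting at $a$ with diameter less than $t$, then at most $\lambda^6t$ edges $f$ with tail on $\pi$ are **exceptional**. This means that $\gamma(f^+)$ does not hit $\pi$ before leaving $B(a,2t)$.

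**Lemma 5.3.** *A uniform element of $\mathcal F$, or of $\mathcal F_y$ with $y\in B_1$, is good with probability at least $1-R^{-20}$.*

*Proof.* Condition 1 follows from Wilson's algorithm, Lemma 2.1, and a union bound.

For condition 2, let $B_5=B(o,5R^2)$. We claim that, outside an event of probability $\preceq e^{-c\lambda^2}$,
$$\#\{x\in B_5:\ d(x,\gamma(a)\setminus\gamma(b))\le s,\ d(x,\gamma(b))\le s\}\preceq\lambda^3s^3\tag{5.2}$$
for all $a,b\in B_5$ and $1\le s\le R^2$.

Sample $\gamma(b)$ first. If its diameter is less than $s$, then (5.2) is trivial. Otherwise run the walk from $a$. Whenever it is within $s$ of $B_5$ and within $2s$ of $\gamma(b)$, start an attempt, which lasts until the walk has moved distance $Cs$. By Lemma 2.1, each attempt hits $\gamma(b)$ with probability $\succeq1/\lambda$. So there are at most $\lambda^3$ attempts, except with probability $e^{-c\lambda^2}$. Every vertex counted in (5.2) is within $O(s)$ of the start of an attempt. A union bound proves the claim.

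Now fix $a$, $t$, and the last vertex of $\pi$. Let $Z$ be the number of exceptional edges, with $Z=0$ if there is no such segment. Condition on $\gamma(a)$ and on the branches of $f_1^+,\dots,f_j^+$, where the edges $f_i$ have tails on $\pi$. Let $K$ be the union of these branches, the roots, and $B(a,2t)^c$, with $\pi$ removed. By Wilson's algorithm, the conditional mean of $Z$ is at most
$$\sum_{f^-\in\pi}\mathbb P_{f^+}(\text{hit }K\text{ before }\pi)=\mathscr C_{\mathrm{eff}}(\pi\leftrightarrow K).$$

Put $\ell(x)=d(x,\pi)+d(x,K)$. Suppose that (5.2) holds. For $s\le t$, at most $O((j+1)\lambda^3s^3)$ vertices have $\ell\le s$. This follows by applying (5.2) to each pair $(f_i^+,a)$, and to $a$ and the vertex following $\pi$ on $\gamma(a)$, if there is one.

The test function $d(x,K)/\ell(x)$ has gradient $\preceq1/\ell$ and vanishes outside $B(a,2t)$. Summing over dyadic values of $\ell$, Dirichlet's principle gives
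$$\mathscr C_{\mathrm{eff}}(\pi\leftrightarrow K)\preceq(j+1)\lambda^3t.$$

This conductance is determined by the revealed branches, as is the exceptional status of $f_1,\dots,f_j$. Expanding $Z^k$ and revealing one branch at a time therefore gives
$$\mathbb E\bigl[Z^k;\ \text{(5.2) holds}\bigr]\le(Ck\lambda^3t)^k.$$
Take $k=\lceil\lambda^2\rceil$, and apply Markov's inequality and a union bound. ∎

For a segment $\pi$ and an edge $f$ with tail on $\pi$, let $t_\pi(f)$ be the least $t\in\{1,2,4,\dots\}$ with the following property: some subsegment $\pi'\ni f^-$ of diameter less than $t$ is hit by $\gamma(f^+)$ before it leaves $B(f^-,3t)$. Put $t_\pi(f)=\infty$ if there is no such $t$. From now on, sums over $t$ run over powers of two.

**Corollary 5.4.** *Let $\pi$ be a segment of size $s$ in a good forest, and let $1\le\xi\le R^2$. If $D^+\subseteq B_2$ contains the $\xi$-neighbourhood of $D$, then*
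$$\sum_{f^-\in\pi\cap D}\min\{t_\pi(f),\xi\}\preceq\lambda^6\sum_{t\le\xi}t\,\min\{t,s\}\bigl(1+N_t(\pi,D^+)\bigr).$$

*Proof.* Cut $\pi$ greedily into consecutive disjoint pieces of diameter less than $t$. At most $1+N_t(\pi,D^+)$ pieces meet $D$. By condition 2, each has at most $\lambda^6\min\{t,s\}$ edges with $t_\pi(f)>t$. The total number of edges in the sum is $\preceq1+N_1(\pi,D^+)$. Finally,
$$\min\{t_\pi(f),\xi\}\le1+2\sum_{t\le\xi}t\,\mathbb 1(t_\pi(f)>t).\qquad∎$$

### 5.2 Bypassing a vertex

**Lemma 5.5.** *Let $F$ be good, and let $\pi$ be a segment from $a$ to $v\neq\partial$. The $\mathbb P_F$-probability that an open path from $a$ reaches $\{o,\partial\}$ while avoiding $v$ is at most $w_a(\operatorname{size}\pi)$.*

*Proof.* We may assume that $\operatorname{size}\pi<\xi(a)$, so that $o\notin\pi$. Let $P$ be the past of $v$. For an edge $f$ with tail in $P$, let $\beta(f)=\gamma(f^+)\setminus\gamma(f^-)$, and put
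$$\theta(f)=\begin{cases}w_{f^-}\bigl(\operatorname{size}(\beta(f)\cup\{f^-\})\bigr)&\text{if }f^+\in P,\\1&\text{if }f^+\notin P.\end{cases}$$

Let $\pi'\subseteq P\cap B(x,r)$ be a segment of size at most $r$, where $1\le r<\xi=\xi(x)$. We claim that
$$\sum_{f^-\in\pi',\ f\notin F}p(f)\theta(f)\le\frac r{2\xi}.\tag{5.3}$$
Indeed, $\rho\asymp\rho(x)$ on $\pi'$, so $p(f)\preceq\lambda^{-11}/\xi$. If $t_{\pi'}(f)=t<\infty$, then $f^+\in P$ and $\beta(f)\subseteq B(f^-,3t)$. Hence $\theta(f)\preceq\min\{t_{\pi'}(f),\xi\}/\xi$. By Corollary 5.4 and condition 1, these minima have sum $\preceq\lambda^6(\lambda^3r^2+r\xi)\preceq\lambda^9r\xi$. The left side of (5.3) is thus $\preceq\lambda^{-2}r/\xi$, which proves the claim for large $R$.

Suppose that the event in the lemma occurs. Consider the open paths from $a$ that avoid $v$, stopped when they reach $o$ or leave $P$. Choose one that uses as few edges outside $F$ as possible, and call these edges $f_1,\dots,f_m$.

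These edges are distinct, $m\geq1$, and $f_1^-\in\pi$. Minimality gives $f_{i+1}^-\in\beta(f_i)$, since otherwise $f_i$ could be skipped. Likewise, either $f_m^+\notin P$ or $o\in\beta(f_m)$. In both cases $\theta(f_m)=1$.

Stop the sequence at the first edge with $\theta=1$. By iterating (5.3), the expected number of such open sequences of length $k$ is at most $2^{-k}w_a(\operatorname{size}\pi)$. Now sum over $k\ge1$. ∎

Let $y\in B_1$ with $\xi(y)\ge1$, let $F\in\mathcal F_y$, and let $y',y''$ be distinct neighbours of $y$. Let $s',s''$ be the sizes of $\gamma(y')$ and $\gamma(y'')$. If these branches first meet at a vertex $v\neq\partial$, let $\ell$ be the larger size of their initial segments up to $v$. Otherwise let $\ell=\infty$.

**Lemma 5.6.** *If $F$ is good, then the $\mathbb P_F$-probability that there are disjoint open paths from $y'$ and $y''$ to $\{o,\partial\}$, both avoiding $y$, is*
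$$\preceq w_y(s'')\,w_y(\min\{s',\ell\}).$$

*Proof.* Lemma 5.5 with $v=y$ and the van den Berg–Kesten inequality [BK] give the bound $Cw_y(s')w_y(s'')$. A branch ending at $\partial$ contributes the trivial factor $1$. If $\ell\ge s''$, then $s'\le\ell+s''\le2\ell$, and this bound suffices.

If $\ell<s''$, then $s'\le2s''$. One of the two paths avoids the meeting vertex $v$, and such a path exists with probability $\preceq w_y(\ell)$. The other exists with probability $\preceq w_y(s'')$. Apply the van den Berg–Kesten inequality again. ∎

### 5.3 Summing over erased loops

*Proof of Proposition 5.1.* By (2.1),
$$\mathbb E^\tau S\le\frac1{\tau_\Lambda}\sum_{y\in B_1}\ \sum_{F\in\mathcal F_y,\ z\in T_y}\ \sum_{e^-=y}\mathbb P_{F\cup\{e\}}(y\text{ is a junction}).$$
On $B_1$ we have $\rho=d(\cdot,\{o,z\})$. Each $y$ contributes at most $\deg(y)\mathbf G(z,y)$, so the vertices with $\rho(y)<2\lambda^{26}$ contribute at most $\lambda^C$ in total.

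The other vertices of $B_1$ are covered by $O(\lambda)$ balls $D=B(x,r/4)$, with $x\in B_1$ and $r=\rho(x)\ge2\lambda^{26}$. Fix one such ball. Put $D^+=B(x,r/2)$ and $\xi=\xi(x)$.

A junction $y\in D$ has open edges to two distinct neighbours $y',y''$ for which the event of Lemma 5.6 occurs. At least one of these edges is not $e$. By (5.1), the contribution of $D$ is
$$\preceq\frac{\lambda^{15}}{r\,\tau_\Lambda}\sum_{y,F,y',y''}\mathbb P_F(\text{the event of Lemma 5.6}).\tag{5.4}$$

**Grouping the terms.** Let $\Phi=F\cup\{(y,y'')\}$. There are two cases.

- If $\Phi$ is a spanning tree, let $\pi$ be the branch of $z$ and let $F_0=\Phi$.
- Otherwise $\Phi$ has exactly one cycle $\pi$, and the path from $z$ leads into it. Obtain $F_0$ by deleting the edge leaving the first vertex of $\pi\cap B_1$, in some fixed ordering of the vertices.

In either case $F_0$ depends only on $\Phi$, the path $\pi$ is a segment of $F_0$ containing $y$, and $s''=s:=\operatorname{size}\pi$. By Lemma 5.3, there are $\preceq|B_1|^2R^{-20}\tau_\Lambda$ terms in which $F$ or $F_0$ is not good. We may discard them.

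Let $f=(y,y')$, and compute $t_\pi(f)$ in $F_0$. We claim that $\min\{s',\ell\}\preceq t_\pi(f)$. The branch of $y'$ is the same in $F$ and $F_0$ until it hits the subsegment $\pi'\ni y$ in the definition of $t_\pi(f)$. If it hits $\pi'$ at or before $y$, then $s'\preceq t_\pi(f)$. If it hits after $y$, then $\ell\preceq t_\pi(f)$.

Regard a cycle as a closed path based at the vertex where the path from $z$ enters it. This changes $N_t=N_t(\pi,D^+)$ by at most one. By Lemma 5.6 and Corollary 5.4, the terms of the sum in (5.4) with a given $\Phi$ have total
$$\preceq\frac{\lambda^6}{\xi}\min\Bigl\{1,\frac s\xi\Bigr\}\sum_{t\le\xi}t\min\{t,s\}(1+N_t)\preceq\frac{\lambda^6}\xi\sum_{t\le\xi}t^2(N_t-1)_+ .\tag{5.5}$$
To check the second inequality, let $t_0$ be the largest power of two not exceeding $\min\{\xi,\max\{1,s/8\}\}$. Since $\pi$ meets $D$, we have $N_t\ge2$ for $t\le t_0$. If there are terms with $t>t_0$, then $s\preceq t_0$. These terms have $N_t\le N_{t_0}$, and $(s/\xi)\sum_{t\le\xi}ts\preceq t_0^2$, so they are absorbed by the term $t=t_0$.

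**Summing over $\Phi$.** Run a simple random walk $X$ from $z$ until it hits $\partial$, erasing its loops chronologically. Its final loop-erasure has the law of the branch of $z$ in a uniform spanning tree. This accounts for the first case.

For the second case, let $\chi$ be a simple path from $z$ in $\Lambda$, and let $g$ be an edge from its last vertex back to $\chi$. The standard product formula for loop-erased walk [LL, Chapter 9] shows that
$$\mathbb E\,\#\{\text{times when the current loop-erasure is }\chi\text{ and the next step is }g\}=\frac{\det\Delta|_{\Lambda\setminus\chi}}{\tau_\Lambda}.$$
The numerator is the number of $\Phi$ that contain $\chi$ and $g$. Thus $\tau_\Lambda^{-1}\sum_\Phi(N_t-1)_+$ is the expected sum of $(N_t-1)_+$ over the erased cycles and the final loop-erasure.

Inserting a cycle $\pi$ into a path increases $N_t(\cdot,D^+)$ by at least $(N_t(\pi,D^+)-1)_+$. Reinserting the erased cycles and applying Lemma 2.1 gives
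$$\frac1{\tau_\Lambda}\sum_\Phi(N_t-1)_+\le\mathbb EN_t(X,D^+)\preceq(r/t)^2 .$$
By (5.4) and (5.5), the ball $D$ contributes $\preceq\lambda^{22}r/\xi=\lambda^{48}$. There are $O(\lambda)$ balls, so the proposition follows. ∎

## 6 Critical exponents

We first pass the known upper bounds to infinite volume. Consider all waves of all avalanches started at $v$ from recurrent sandpiles on $\Lambda$. They correspond bijectively to $\mathcal F_v$, with $T_v$ the set toppled by the wave [IKP, BHJ]. Lemma 2.2 therefore gives
$$\mathbb P_\Lambda(\mathrm{AvC}_v\not\subseteq B(v,r))\preceq r^{-1}\log^2(2r).\tag{6.1}$$
Dhar's formula [D] states that $x$ topples $\mathbf G_\Lambda(v,x)\leq\mathbf G(v,x)$ times in expectation.

The avalanche in which only vertices of a fixed ball may topple depends on finitely many heights. So both bounds pass to any weak limit. By (6.1), a lower bound on $\mathbb P_\Lambda(z\in\mathrm{AvC}_v)$ for all large $\Lambda$ passes to the limit too.

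*Proof of Theorem 1.2.* The upper bound follows from Dhar's formula. For the lower bound, take $o=v$ and use the environment of Section 4.

By (2.2) and Lemma 5.2,
$$L_\omega u(y)\ge n\delta_o(y)-\omega(y)\mathbb 1(y\text{ is a junction}).$$
Apply the Green's function of $L_\omega$ killed outside $B_1$. Since $u\ge0$, we obtain, for every $\eta$,
$$u(z)\ge n\Bigl(\mathbf G_\omega(z,o)-\max_{x\notin B_1}\mathbf G_\omega(x,o)\Bigr)-S .$$
By (2.1) and Lemma 2.2,
$$\mathbb E^\tau\max_{x\notin B_1}\mathbf G_\omega(x,o)\le\frac{\#\{F\in\mathcal F_o:T_o\not\subseteq B_1\}}{\tau_\Lambda}\preceq\lambda^2R^{-2}.$$
Combine this with Propositions 4.1 and 5.1 and Markov's inequality. With $\mathbb P^\tau$-probability $\succeq1$, we have
$$u(z)\ge cn/R-\lambda^{C+1}\qquad\text{for every }\eta .$$
The right side is positive for $n=\lceil R\lambda^{C+2}\rceil$. Corollary 3.2 now gives $\mathbb P_\Lambda(z\in\mathrm{AvC}_o)\succeq R^{-1}\lambda^{-C-2}$ for all large $\Lambda$. ∎

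*Proof of Theorem 1.1.* The bounds on the diameter follow from Theorem 1.2 and (6.1).

For the upper bound on the size, (6.1) and Dhar's formula give
$$\mathbb P(|\mathrm{Av}_v|\ge n)\preceq r^{-1}\log^2(2r)+r^2/n .$$
Take $r=\lceil n^{1/3}\log^{2/3}n\rceil$.

For the lower bound, choose a constant $K$ such that the annulus $B(v,Kr)\setminus B(v,r)$ has $\asymp r^3$ vertices. Let $Z$ be the number of these vertices that topple. By Theorem 1.2 and (6.1), for large $r$,
$$r^2\log^{-C}r\preceq\mathbb EZ\preceq n\,r^{-1}\log^2r+r^3\,\mathbb P(Z\ge n).$$
For $r=\lceil n^{1/3}\log^{C+1}n\rceil$ and large $n$, the first term on the right is negligible compared with the left side. Hence
$$\mathbb P(|\mathrm{AvC}_v|\ge n)\succeq r^{-1}\log^{-C}r\succeq n^{-1/3}\log^{-2C-1}n .$$
Small values of $n$ follow by monotonicity. ∎
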